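\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\bK}{\mathbf K}

\title[Centrally symmetric convex analytic domains]{Every centrally symmetric convex analytic plane domain is spectrally determined among convex analytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

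\begin{document}

\begin{abstract}
We prove that a centrally symmetric convex plane domain with real analytic boundary is determined by its Dirichlet spectrum among all convex analytic domains. There is no genericity, non-degeneracy or length spectrum hypothesis, and the second domain is not assumed to be symmetric. The main step applies to every convex analytic domain: its heat invariants determine the phase shifts of the exterior problem, the logarithmic capacity, and the moduli of the coefficients of the exterior Riemann map. It also follows that, for convex analytic domains, the heat invariants determine the spectrum, and isospectral deformations through axially symmetric domains are trivial.
\end{abstract}

\maketitle
\refstepcounter{section}

Let $\mathcal C$ be the class of bounded convex domains $\Omega\subset\R^2$ whose boundary $\Gamma$ is a regular real analytic curve. The curvature is allowed to vanish. A domain is \emph{centrally symmetric} if a half turn about some point maps it to itself. In this article we show that every centrally symmetric member of $\mathcal C$ is determined by its spectrum within $\mathcal C$.

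Less than the spectrum is needed. If $\lambda_j$ are the Dirichlet eigenvalues of $\Omega$, then
\[
\sum_j e^{-t\lambda_j}\sim\sum_{j\ge0}c_j(\Omega)\,t^{j/2-1},\qquad t\to0^+ .
\]
The coefficients $c_j(\Omega)$ are the \emph{heat invariants}.

\begin{theo}\label{MAIN}
Let $\Omega_1,\Omega_2\in\mathcal C$, and let $\Omega_1$ be centrally symmetric. If the two domains have the same Dirichlet spectrum, or only the same heat invariants, then they are congruent.
\end{theo}

Kac's question \cite{Ka66} has a negative answer for polygons \cite{GWW92}. For analytic domains, Zelditch proved spectral determination within generic classes with two axes of symmetry \cite{Ze00} and with one \cite{Ze09}. The result closest to ours is that of Hezari and Zelditch \cite{HZ21}. There both domains are centrally symmetric and carry a non-degenerate bouncing ball orbit of a prescribed length. That length and its double must be simple in the length spectrum, some resonances are excluded, and the curvature must have non-zero derivative at the ends of the orbit. The last condition fails for ellipses, and \cite{HZ21} asks whether a centrally symmetric analytic domain with the spectrum of an ellipse is an ellipse. (For small eccentricity this is known among all smooth domains \cite{HZ22}.) For convex domains, Theorem \ref{MAIN} removes all of these conditions, as well as the symmetry of the second domain, and so answers this question.

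The theorem rests on new spectral invariants, which exist with or without symmetry. Let
\[
\Psi(w)=b_{-1}w+b_0+\sum_{n\ge1}b_nw^{-n},\qquad b_{-1}>0,
\]
map $\{|w|>1\}$ conformally onto the exterior of $\Omega$. The number $b_{-1}$ is the logarithmic capacity. For $\ka>0$, let $\mathcal S_\ka$ and $\mathcal I_\ka$ be the integral operators on $\Gamma$ with kernels $K_0(\ka|x-y|)$ and $I_0(\ka|x-y|)$, where $K_\nu$, $I_\nu$ are the modified Bessel functions. The first is an isomorphism $H^{-1/2}\to H^{1/2}$ and the second is smoothing. The eigenvalues of $\mathcal S_\ka^{-1}\mathcal I_\ka$ encode the phase shifts of the obstacle $\Omega$, continued to imaginary frequency.

\begin{theo}\label{EXT}
Suppose that $\Omega_1,\Omega_2\in\mathcal C$ have the same heat invariants. Then:
\begin{enumerate}
\item They have the same capacity, and the same $|b_n|$ for every $n\ge1$.
\item For every $\ka>0$, their operators $\mathcal S_\ka^{-1}\mathcal I_\ka$ have the same non-zero eigenvalues, with multiplicities.
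\item They have the same Dirichlet spectrum.
\end{enumerate}
\end{theo}

\begin{coro}\label{COR}
The following hold in the class $\mathcal C$.
\begin{enumerate}
\item The spectrum determines the group of rotational symmetries.
\item If $\Omega_t$, $0\le t\le1$, is an isospectral family, continuous in the Hausdorff metric, and each $\Omega_t$ has an axis of symmetry, then all $\Omega_t$ are congruent.
\item A domain with $b_n\ge0$ for all $n\ge1$ is determined by its spectrum.
\end{enumerate}
\end{coro}

Part (2) is a global counterpart, for analytic boundaries and the Laplace spectrum, of the rigidity theorem of De Simoi, Kaloshin and Wei \cite{DKW17} for smooth axially symmetric domains near a circle. See \cite{PT16,FKS25} for rigidity with two axes, and \cite[Problem 6]{Ze14} for the general problem. For the Steklov spectrum, non-congruent isospectral pairs in $\mathcal C$ were found recently \cite{HST26}.

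The length hypotheses of \cite{Ze09,HZ21} serve to isolate one orbit in the wave trace. We do not use the singularities of the wave trace at positive times. The proof has three steps.

In Section \ref{COVER} we observe that, up to signs, the heat invariants are also those of the universal cover of the exterior of $\Omega$. No ray on this cover returns to its starting point, and we show that the formal series determines a resolvent trace on the cover exactly. That the high orders of the Weyl series contain global information was proposed by Berry and Howls \cite{BH94}. Our tool is a local form of complex scaling \cite{AC71}.

In Section \ref{FLUX} we study this trace at \emph{low} frequency. It is an average over Aharonov--Bohm fluxes, and we show that the average can be undone. This is analogous to recovering a Bloch variety from its density of states \cite{GKT93}. The role of the capacity in low energy scattering is well known; see \cite{CD22}.

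In Section \ref{SYM} we let $\ka\to\infty$ in Theorem \ref{EXT}(2). The largest eigenvalues come from the diameters of $\Omega$ and from no other orbit. Their expansions give the Taylor series of the boundary at the end of a diameter, even if the diameters are degenerate or there are several of them. Here we adapt the decoupling of even and odd Taylor coefficients in \cite{Ze09,HZ21}, and the use of the second Bohr--Sommerfeld term in \cite{CdV11}.

\begin{rema}
The theorem of \cite{HZ21} also covers non-convex domains and Neumann conditions, which we do not treat. Convexity is essential in Section \ref{COVER}. For a general $\Omega\in\mathcal C$, Theorem \ref{EXT} reduces the inverse spectral problem to finding the arguments of the $b_n$. We do not solve that problem in general.
\end{rema}

\section{Heat invariants and the cover of the exterior domain}\label{COVER}

\subsection{A boundary trace of the resolvent}
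Let $P\ge0$ be the Dirichlet Laplacian of a flat surface with boundary, and let $x_0$ be a smooth boundary point. For $\Re\ka>0$, elliptic regularity gives $\varphi\in L^2$ with
\begin{equation}\label{q}
\p_n\big[(P+\ka^2)^{-2}f\big](x_0)=\int f\varphi\,d\mathrm{vol},
\qquad\text{and we put}\qquad q(x_0,\ka)=\int\varphi^2\,d\mathrm{vol}.
\end{equation}
Thus $q$ is $\p_n\p_{n'}$ of the kernel of $(P+\ka^2)^{-4}$ at $(x_0,x_0)$. It is holomorphic in $\ka$, and polynomially bounded for $\Re\ka\ge1$.

If two surfaces agree within distance $T\ge1$ of $x_0$, then
\begin{equation}\label{local}
|q(x_0,\ka)-q'(x_0,\ka)|\le C|\ka|^Ne^{-T\Re\ka},\qquad\Re\ka\ge1,
\end{equation}
with constants depending only on the geometry within distance $1$ of $x_0$. Indeed, $(P+\ka^2)^{-4}$ is the integral over $t>0$ of $e^{-\ka t}\cos(t\sqrt P)$ times a polynomial in $t$ and $1/\ka$. The boundary traces of the two wave kernels are derivatives of fixed order of bounded functions of $t$, and they agree for $t<2T$ by finite propagation speed.

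Let $\Omega\in\mathcal C$ have curvature $\mathsf k(s)\ge0$, where $s$ is arclength. The universal cover $\widetilde E$ of the exterior of $\Omega$ is the half plane $\{(s,y):y>0\}$ with the metric
\begin{equation}\label{metric}
dy^2+(1+y\,\mathsf k(s))^2ds^2 .
\end{equation}
For small negative $y$ the same formula describes a collar inside $\Omega$. Choose any origin, let $n$ be the outward normal of $\Omega$, and define
\[
F^{\rm int}(\ka)=\int_\Gamma(x\cdot n)\,q_\Omega(x,\ka)\,ds,\qquad
F^{\rm ext}(\ka)=\int_\Gamma(x\cdot n)\,q_{\widetilde E}(x,\ka)\,ds .
\]
Rellich's identity \cite{Re40} states that $\int_\Gamma(x\cdot n)(\p_nu_j)^2ds=2\lambda_j$ for normalized eigenfunctions. Hence
\[
F^{\rm int}(\ka)=\sum_j\frac{2\lambda_j}{(\lambda_j+\ka^2)^4}
=-\frac13\int_0^\infty t^3e^{-\ka^2t}\,\frac{d}{dt}\sum_je^{-t\lambda_j}\,dt,
\]
and the heat invariants determine the asymptotic expansion of $F^{\rm int}$ as $\ka\to+\infty$.

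\begin{prop}\label{SUM}
If $\Omega_1,\Omega_2\in\mathcal C$ have the same heat invariants, then $H=F_1^{\rm ext}-F_2^{\rm ext}$ vanishes identically in $\Re\ka>0$.
\end{prop}

We use two standard facts. The first concerns complex metrics $\alpha^2dy^2+\beta^2ds^2$, with $\alpha,\beta$ smooth and non-zero, on the closure of a box $B_T=\{|s|<T,\ 0<y<T\}$. Impose Dirichlet conditions on all sides, and define $q$ at $x_0=(0,0)$ by \eqref{q}, with $\p_n=\alpha^{-1}\p_y$ and $d\mathrm{vol}=\alpha\beta\,ds\,dy$. By the Lax--Milgram lemma in $L^2(ds\,dy)$ and elliptic regularity near $x_0$, this makes sense in the following two cases, and $q$ depends holomorphically on holomorphic parameters.
\begin{itemize}
\item[(a)] $\ka=1$ and $\alpha,\beta$ are $C^5$-close to $1$. Then $q$ is bounded independently of $T\ge1$.
\item[(b)] The number $\ka^2$ and all values of $\alpha^{-2}$, $\beta^{-2}$ lie in a sector of opening at most a fixed angle less than $\pi$, and $|\ka|$ is large enough to absorb the first order terms. Then $q=O(|\ka|^N)$.
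\end{itemize}
The second fact is a case of the two constants theorem. If $f$ is holomorphic with $|f|\le M$ on $|z|\le2\rho$, and $|f|\le M\eta$ on the real diameter, where $\eta\le 1$, then
\begin{equation}\label{two}
|f(z)|\le M\eta^{1/3}\qquad\text{for }|z|\le\rho .
\end{equation}

\subsection{From the interior to the exterior}

\begin{lemm}\label{SMALL}
Under the hypothesis of Proposition \ref{SUM}, $H(\ka)=O(e^{-c\ka})$ as $\ka\to+\infty$, for some $c>0$.
\end{lemm}

\begin{proof}
For either domain put $f(h)=h^{-4}F^{\rm ext}(1/h)$ if $h>0$, and $f(h)=h^{-4}F^{\rm int}(1/|h|)$ if $h<0$. Consider
\[
g_h=dy^2+\big(1+hy\,\mathsf k(s_0+hs)\big)^2ds^2,\qquad y>0 .
\]
For $h>0$ this is $\widetilde E$ magnified by $1/h$ about the boundary point $s_0$. For $h<0$ it is the interior collar magnified by $1/|h|$. Let $f_n(h)$, $n\ge2$, be the integral over $s_0\in\Gamma$, with the same weight as in $F^{\rm int}$, of the quantity $q$ for $(B_n,g_h)$ and $\ka=1$.

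Fix a small $\rho>0$. Since $\mathsf k$ is analytic, (a) shows that the $f_n$ are holomorphic and uniformly bounded on $|h|\le4\rho/n$. For real $h\ne0$ in this disc, scaling and \eqref{local} give $|f(h)-f_n(h)|\le Ce^{-n/2}$. By \eqref{two}, the differences $d_n=f_{n+1}-f_n$ satisfy
\[
|d_n(h)|\le Ce^{-n/6},\qquad|h|\le\rho/n .
\]
Let $\gamma_j$ be the sum of the $j$th Taylor coefficients of $f_2,d_2,d_3,\dots$. It converges by Cauchy's estimates.

For small real $h\ne0$ let $n(h)=\lfloor\rho/(2|h|)\rfloor$. Then $f=f_2+\sum_{n\le n(h)}d_n+O(e^{-n(h)/2})$. We apply Cauchy's estimates to the Taylor remainder of $d_n$ when $n\le n(h)$, and to its Taylor polynomial when $n>n(h)$. This gives, for every $J\ge1$,
\[
\Big|f(h)-\sum_{j<J}\gamma_jh^j\Big|\le CJ\sum_{n\ge2}\Big(\frac{2n|h|}{\rho}\Big)^Je^{-n/6}\le C_1^{J+1}J!\,|h|^J .
\]
Taking $h<0$, we see that the $\gamma_j$ are determined by the heat invariants. Taking $h>0$, we get $h^{-4}|H(1/h)|\le2C_1^{J+1}J!\,h^J$ for all $J$. Now choose $J=\lfloor1/(C_1h)\rfloor$.
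\end{proof}

\subsection{Complex scaling on the cover}

\begin{lemm}\label{SECTOR}
For every $T\ge2$ there are $\delta\in(0,\pi/4)$, $\ka_0>0$, and a function $H_T$, holomorphic and polynomially bounded in $\{|\ka|\ge\ka_0,\ 0\le\arg\ka\le\frac\pi2+\delta\}$, such that
\[
|H_T(\ka)-H(\ka)|\le C_T|\ka|^Ne^{-T\Re\ka/6},\qquad |\ka|\ge\ka_0,\quad 0\le\arg\ka\le\pi/4 .
\]
\end{lemm}

\begin{proof}
It is enough to prove this for $q_{\widetilde E}(x_0,\ka)$, uniformly in $x_0$. Measure $s$ from $x_0$. Let $b(s)=\sinh(Ms)/M$, where $M=1+2T\max|\mathsf k'|$. Pull \eqref{metric} back to $B_T$ by the map $(s,y)\mapsto(s+zb(s),(1+z)y)$. This gives
\[
\alpha=1+z,\qquad\beta=\big(1+zb'(s)\big)\big(1+(1+z)\,y\,\mathsf k(s+zb(s))\big),
\]
which are holomorphic for small complex $z$. Call the resulting boundary trace $q_z$. Because $\mathsf k\ge0$,
\[
\p_z\log\beta\,\big|_{z=0}=b'+\frac{y(\mathsf k+b\,\mathsf k')}{1+y\,\mathsf k}\ge\cosh Ms-\tfrac12|\sinh Ms|\ge\tfrac12 .
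\]
Hence, for $z=-i\sigma$ with $\sigma>0$ small, the arguments of $\alpha^{-2}$ and $\beta^{-2}$ lie in $[\sigma/2,\pi/4]$. By (b), $q_{-i\sigma}$ is holomorphic and polynomially bounded for large $\ka$ with $0\le\arg\ka\le\pi/2+\sigma/8$.

If $0\le\arg\ka\le\pi/4$, then (b) applies to all $|z|\le2\sigma$. For real $z$, $q_z$ belongs to a box in $\widetilde E$ which contains the ball of radius $T/2$ about $x_0$. So $q_z-q_{\widetilde E}=O(|\ka|^Ne^{-T\Re\ka/2})$ for real $z$, by \eqref{local}. Applying \eqref{two} in the variable $z$ gives the required bound at $z=-i\sigma$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{SUM}}]
Let $t_0$ be the supremum of those $t$ for which $H(\ka)=O(e^{-t\ka})$ as $\ka\to+\infty$. By Lemma \ref{SMALL}, $t_0>0$. Suppose that $t_0<\infty$, and apply Lemma \ref{SECTOR} with $T=12t_0+2$. Choose $t<t_0$ such that $t_1=t(1+\tan\delta)$ lies in $(t_0,2t_0)$.

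The function $H_T(\ka)\exp\big(t(1-i\tan\delta)\ka\big)$ is of exponential type, and it is polynomially bounded on the rays $\arg\ka=0$ and $\arg\ka=\pi/2+\delta$. By the Phragm\'en--Lindel\"of principle it is polynomially bounded between them. On the ray $\arg\ka=\pi/4$ we obtain $H=O(|\ka|^Ne^{-t_1\Re\ka})$. Since $H$ is real on the real axis, this also holds on $\arg\ka=-\pi/4$. By Phragm\'en--Lindel\"of again, it holds on the positive axis, which contradicts $t_1>t_0$.

Thus $t_0=\infty$. A polynomially bounded holomorphic function on $\Re\ka\ge1$ which decays faster than every exponential along the real axis is zero.
\end{proof}

\section{Phase shifts of the exterior domain; Proof of Theorem \ref{EXT}}\label{FLUX}

Throughout this section $\Omega_1,\Omega_2\in\mathcal C$ have the same heat invariants. Translate each domain so that $b_0=0$. Since $b_0$ is an average of boundary points, the origin then lies in $\Omega_i$. After a common dilation, both closures lie in the open unit disc. We write
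\[
z=re^{i\theta},\qquad\ep=\ka^2/4,\qquad C_i=\text{the capacity of }\Omega_i .
\]

\subsection{The average over fluxes}
A function on $\widetilde E$ has \emph{flux} $a$ if it is multiplied by $e^{2\pi ia}$ under $\theta\mapsto\theta+2\pi$. On the circle $r=1$ we expand such functions in the modes $e^{i\nu\theta}$, where $\nu=a+n$ and $n\in\Z$. In this way the spaces for different $a$ are identified.

Let $A_i=\{r<1\}\setminus\overline{\Omega}_i$. For $f$ of flux $a$, let $u=\mathcal P_if$ be the solution of flux $a$ of $\Delta u=4\ep u$ over $A_i$, with $u=0$ on $\Gamma_i$ and $u=f$ on $r=1$. Here $\Delta=4\p_z\p_{\bar z}$. Put $N_if=\p_ru|_{r=1}$.

For real $a$, the Dirichlet Laplacian of flux $a$ over $A_i$ has a positive lower bound independent of $a$. Therefore $N_i(a,\ep):H^1\to L^2$ is holomorphic in a region $|\Im a|<\eta_0$, $|\ep|<\ep_0$. It differs from $\operatorname{diag}|n|$ by an operator bounded on all Sobolev spaces, and $N_1-N_2$ is smoothing. For real $a$ we have $N_i(a,0)\ge c>0$. For real $a$ and $\ka>0$, set
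\begin{equation}\label{D}
Q=\operatorname{diag}\Big(-\frac{\ka K_\nu'(\ka)}{K_\nu(\ka)}\Big),\qquad M_i=N_i+Q,\qquad D=\det\big(M_2^{-1}M_1\big).
\end{equation}
The $M_i$ are positive and invertible, and the Fredholm determinant $D$ is positive and $1$-periodic in $a$.

\begin{lemm}\label{AVERAGE}
For small $\ep>0$, $\int_0^1\log D\,da$ is the sum of a constant multiple of $\log\ep$ and a function holomorphic at $\ep=0$.
\end{lemm}

\begin{proof}
By the Floquet decomposition, $F^{\rm ext}=\int_0^1F^a\,da$, where $F^a$ is the same boundary trace for the exterior Laplacian of flux $a$. Over $A$, the resolvent of that operator at $-\ka^2$ equals the Dirichlet resolvent of $A$ plus $\mathcal PM^{-1}\mathcal P^*$. The first term contributes a function holomorphic at $\ep=0$, uniformly in $a$. Modulo such functions,
\begin{equation}\label{Fa}
F^a\equiv-\tfrac16\,\p_{\ka^2}^3\Tr(M^{-1}B),\qquad\text{where }\ \langle Bf,f\rangle=\int_\Gamma(x\cdot n)\,|\p_n\mathcal Pf|^2ds .
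\end{equation}
The operator $B$ is smoothing. If $\Delta u=\ka^2u$, then
\[
\operatorname{div}\Big(2\Re\big((x\cdot\nabla\bar u)\nabla u\big)-x|\nabla u|^2-\ka^2x|u|^2\Big)=-2\ka^2|u|^2 .
\]
Integrating over $A$, and using $\ka\p_\ka N=2\ka^2\mathcal P^*\mathcal P$, we get $B=\ka\p_\ka N+N^2-\nu^2-\ka^2$. Bessel's equation gives $\ka\p_\ka Q=Q^2-\nu^2-\ka^2$. Since $N^2-Q^2=MN-QM$, it follows that
\[
M^{-1}B=M^{-1}\ka\p_\ka M+N-M^{-1}QM .
\]
The operator $U=M_2^{-1}M_1$ is the identity plus a smoothing operator. With $Y=M_2^{-1}QM_2$, the last terms for the two domains differ by $U^{-1}[Y,U-I]$, which has trace zero. Hence
\[
\Tr(M_1^{-1}B_1)-\Tr(M_2^{-1}B_2)=\ka\p_\ka\log D+\Tr(N_1-N_2).
\]
The last trace is holomorphic at $\ep=0$. By \eqref{Fa} and Proposition \ref{SUM}, so is $\p_\ep^3\,\ep\p_\ep\int_0^1\log D\,da$. Now integrate in $\ep$.
\end{proof}

\subsection{The determinant as a function of three variables}
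We have $I_\nu(\ka r)=\ep^{\nu/2}\Phi_\nu(r)$, where
\[
\Phi_\nu(r)=\sum_{j\ge0}\frac{\ep^jr^{\nu+2j}}{j!\,\Gamma(\nu+j+1)}
\]
is entire in $(\nu,\ep)$. For $\nu=a+n\notin\Z$, the function $K_\nu=\pi(I_{-\nu}-I_\nu)/(2\sin\pi\nu)$ at $\ka r$ is a multiple of $\Phi_{-\nu}-\ep^a\ep^n\Phi_\nu$. We replace $\ep^a$ by an independent variable $X$, and put
\[
\varphi_n=\begin{cases}\Gamma(1-\nu)\,(\Phi_{-\nu}-X\ep^n\Phi_\nu),&n\ge0,\\[2pt]
\Gamma(1+\nu)\,(\Phi_\nu-X^{-1}\ep^{-n}\Phi_{-\nu}),&n<0,\end{cases}
\qquad Q_n=-\frac{\varphi_n'(1)}{\varphi_n(1)} .
\]
With $Q=\operatorname{diag}(Q_n)$, the formulas for $M_i$ and $D$ in \eqref{D} define a function $D(a,\ep,X)$. The determinant of Lemma \ref{AVERAGE} is $D(a,\ep,\ep^a)$. Relabelling the modes gives
\begin{equation}\label{shift}
D(a+1,\ep,X\ep)=D(a,\ep,X).
\end{equation}
Let $\Sigma=\{|\Im a|<\eta_0\}\setminus\Z$. This set is connected.

\begin{lemm}\label{CHARTS}
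\textup{(i)} There are functions $\xi_i(a,\ep)$, holomorphic near $\Sigma\times\{0\}$, with
\[
\xi_i(a,0)=C_i^{-2a}\,\frac{\Gamma(1+a)}{\Gamma(1-a)},\qquad\xi_i(-a,\ep)=\frac1{\xi_i(a,\ep)},
\]
such that $D\cdot(X-\xi_2)/(X-\xi_1)$ is holomorphic and non-zero near $\Sigma\times\{0\}\times\C^*$.

\textup{(ii)} Put $u=X$ and $v=\ep/X$. Then $D$ is a non-zero holomorphic function of $(a,u,v)$ near $\Sigma\times\{(0,0)\}$.

\textup{(iii)} Fix $0<\eta<1/2$ and put $X=e^{-aL}$. There are $c,L_0>0$ such that $\log D$ is holomorphic in $(a,\ep,L)$ near the set
\[
-\eta\le a\le\eta,\qquad L\ge L_0,\qquad|\ep|\le ce^{-\eta L},
\]
and is bounded on this set.
\end{lemm}

\begin{proof}
Let $a$ range over a compact set of non-integers. When $\ep$, $\ep X$ and $\ep/X$ are small, the series for $\Phi_\nu$ gives, uniformly in $n\ne0$,
\begin{equation}\label{uniform}
\varphi_n(1)-1,\quad\varphi_n'(1)+\operatorname{sgn}(n)\,\nu\,\varphi_n(1)\ =\ O\big(|\ep|+|\ep X|+|\ep/X|\big).
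\end{equation}

(i) Multiply the zeroth column of both $M_i$ by $\varphi_0(1)$. This does not change $D$. By \eqref{uniform}, the resulting operators $\widehat M_i:H^1\to L^2$ are holomorphic near $\Sigma\times\{0\}\times\C^*$ and Fredholm of index zero. The kernel of $\widehat M_i$ corresponds to the \emph{admissible solutions}. These are the solutions of flux $a$ of $\Delta U=4\ep U$ on $\widetilde E$ which vanish on $\Gamma_i$ and whose $n$th mode for $r\ge1$ is a multiple of $\varphi_n$.

Let $\ep=0$, and note that $r^{-\nu}e^{i\nu\theta}=\bar z^{-\nu}$. An admissible solution is then a series in $z^{a+n}$, $n\le0$, plus a series in $\bar z^{-a-n}$, $n\ge0$. Its holomorphic and antiholomorphic parts continue to all of $\widetilde E$. So in the coordinate $w=\Psi^{-1}(z)$,
\[
U=\sum_{n\le0}f_nw^{a+n}+\sum_{n\ge0}g_n\bar w^{-a-n}.
\]
Vanishing on $|w|=1$ forces $U$ to be a multiple of $w^a-\bar w^{-a}$. The zeroth mode of this function is $C_i^{-a}z^a-C_i^a\bar z^{-a}$. It is admissible exactly when $X$ has the value $\xi_i(a,0)$ in the statement.

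Near any given point with $\ep=0$, add a fixed finite rank operator to $\widehat M_2$ to obtain an invertible family $M_*$. Then $D=\delta_1/\delta_2$, where $\delta_i=\det(M_*^{-1}\widehat M_i)$ is holomorphic. At $\ep=0$, the operators $\widehat M_i$ and $M_*$ depend on $X$ through one column, which is affine in $X$. Thus $\delta_i(a,0,X)$ is a quotient of affine functions, and its zero is simple. The implicit function theorem gives $\xi_i$. The kernel of $\widehat M_i$ at $X=\xi_i(a,\ep)$ is a line depending holomorphically on $\ep$. Finally, by Green's formula, $M_i(-a,\ep,1/X)$ is the transpose of $M_i(a,\ep,X)$ for the bilinear pairing on the circle. This gives the symmetry of $\xi_i$.

(ii) We have $X\ep^n=u(uv)^n$ for $n\ge0$, and $X^{-1}\ep^{-n}=v(uv)^{-n-1}$ for $n<0$. So $M_i$ is holomorphic in $(a,u,v)$. At $u=v=0$ the computation above applies with $f_0=0$, and shows that $M_i$ is invertible.

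(iii) At $a=0$ we have $X=1$ and $\Phi_{-n}=\ep^n\Phi_n$. Hence $\varphi_0/a$, and $\varphi_n$ for $n\ne0$, are holomorphic in the disc $|a|\le\eta$. By the maximum principle on this disc, \eqref{uniform} holds there with right side $O(|\ep|e^{\eta L})$. Likewise $\varphi_0(1)/a$ and $\varphi_0'(1)/a$ differ by $O(|\ep|e^{\eta L})$ from their values at $\ep=0$.

For $\ep=0$, real $a$ and large $L$, we have
\[
\frac{\varphi_0(1)}a=\frac{1-e^{-aL'}}a\ge c,\qquad Q_0=a\coth\frac{aL'}2\in(0,C],\qquad
\text{where }L'=L-\frac1a\log\frac{\Gamma(1-a)}{\Gamma(1+a)} .
\]
So $M_i\ge N_i\ge c$ at $\ep=0$, and $M_i:H^1\to L^2$ is uniformly invertible. This persists when $|\ep|e^{\eta L}$ is small, and (iii) follows.
\end{proof}

\subsection{Undoing the average}

\begin{prop}\label{BLOCH}
We have $\xi_1=\xi_2$. Moreover, in the region of Lemma \ref{CHARTS}\textup{(iii)}, $D$ does not depend on $L$.
\end{prop}

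\begin{proof}
Let $l\in\{0,1,\dots,\infty\}$ be the first order in $\ep$ at which the Taylor coefficients of $\xi_1$ and $\xi_2$ differ as functions on $\Sigma$. Write $X\p_X\log D=\sum_j\ep^jR_j(a,X)$. By Lemma \ref{CHARTS}(i), $R_j$ is meromorphic in $X\in\C^*$.

\emph{Step 1.} We claim that, for every finite $j\le l$ and every $a\in\Sigma$,
\begin{equation}\label{Rj}
R_j(a,X)=\text{the coefficient of $\ep^j$ in }\ \frac X{X-\xi_1}-\frac X{X-\xi_2}.
\end{equation}
Suppose this holds for smaller indices, so that $R_0=\dots=R_{j-1}=0$. By Lemma \ref{CHARTS}(ii), and since $X\p_X=u\p_u-v\p_v$,
\begin{equation}\label{corner}
X\p_X\log D=\sum_{k\ne k'}c_{kk'}(a)\,u^kv^{k'} .
\end{equation}
Comparing expansions, and using \eqref{shift} for the second formula, we find
\[
R_{k'}(a,X)=\sum_{k\ne k'}c_{kk'}(a)X^{k-k'}\quad(X\text{ small}),\qquad
R_k(a-1,X)=\sum_{k'\ne k}c_{kk'}(a)X^{k-k'}\quad(X\text{ large}).
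\]
Hence $c_{kk'}=0$ whenever $\min(k,k')<j$. The same two formulas now show that $R_j$ vanishes at $X=0$ and at $X=\infty$, for every $a\in\Sigma$. So does the right side of \eqref{Rj}. By Lemma \ref{CHARTS}(i), the difference of the two sides is holomorphic on $\C^*$. It is therefore zero, which proves the claim.

\emph{Step 2.} Suppose that $l<\infty$. We evaluate the integral of Lemma \ref{AVERAGE} over the period $[-\eta,1-\eta]$, where $\eta<1/(l+2)$ is small. Here $X=\ep^a$, that is, $L=\log(1/\ep)$.

On $[\eta,1-\eta]$, both $u=\ep^a$ and $v=\ep^{1-a}$ are at most $\ep^\eta$. By Step 1, every monomial $u^kv^{k'}$ in $\log D$ has $k=k'$ or $\min(k,k')\ge l$. This interval therefore contributes a polynomial in $\ep$ plus $O(\ep^{l+\eta})$.

On $[-\eta,\eta]$, Lemma \ref{CHARTS}(iii) and Cauchy's estimates give
\[
\log D=\sum_{j\le l}\ep^jG_j(a,L)+O\big((\ep e^{\eta L})^{l+1}\big),\qquad\p_LG_j=-aR_j(a,e^{-aL}).
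\]
The remainder is $O(\ep^{l+\eta})$, by the choice of $\eta$. For $j<l$, $G_j$ does not depend on $L$. By \eqref{Rj}, $G_l$ is the sum of a function of $a$ alone and
\[
Y(a,L)=\text{the coefficient of $\ep^l$ in }\ \log\frac{1-(X/\xi_1)^{\operatorname{sgn}a}}{1-(X/\xi_2)^{\operatorname{sgn}a}} .
\]
Write $\xi_i(a,0)=e^{-a\beta_i(a)}$. The $\beta_i$ are analytic near $0$, and $\beta_1-\beta_2=2\log(C_1/C_2)$.

If $l=0$, then $C_1\ne C_2$ and
\[
Y=-\int_{\beta_2}^{\beta_1}\frac{|a|\,d\beta}{e^{|a|(L-\beta)}-1}.
\]
In this case put $p=1$.

If $l\ge1$, then $\beta_1=\beta_2=\beta$, and $\log(\xi_1/\xi_2)=\ep^ls(a)+O(\ep^{l+1})$. Here $s$ is odd, holomorphic on $\Sigma$, and not identically zero. We get
\[
Y=\frac{\operatorname{sgn}(a)\,s(a)}{e^{|a|(L-\beta)}-1},\qquad\p_LG_l=-\frac{a\,s(a)}{4\sinh^2\big(a(L-\beta)/2\big)} .
\]
The second formula also holds for small complex $a\ne0$, and its left side is holomorphic at $a=0$. Thus $s$ is holomorphic at $0$, where it vanishes to a finite odd order $p$. Take $\eta$ so small that $s$ has no other zero in $[-\eta,\eta]$.

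In both cases $Y$ has constant sign, and $|Y|$ is comparable to $|a|^p/(e^{|a|L}-1)$. Hence $|\int_{-\eta}^\eta Y\,da|$ is comparable to $L^{-p-1}$. Also $G_l-Y$ is bounded, as one sees by fixing $L$. We have shown that $\int_0^1\log D\,da$ differs from a polynomial in $\ep$ by a quantity of exact order
\[
\ep^l\,\big(\log(1/\ep)\big)^{-p-1}.
\]
This contradicts Lemma \ref{AVERAGE}.

Therefore $l=\infty$, and all $R_j$ vanish by Step 1. So $\p_LD=0$ for $a\ne0$, and for $a=0$ by continuity.
\end{proof}

\subsection{The invariants}

\begin{proof}[\textbf{Proof of Theorem \ref{EXT}}]
(1) The equality $\xi_1(a,0)=\xi_2(a,0)$ gives $C_1=C_2$. We compute the next Taylor coefficient for either domain, with $0<a<1$.

Let $U_0+\ep U_1+\cdots$ be the admissible solution for $X=\xi(a,\ep)$, with $U_0=w^a-\bar w^{-a}$. Since $b_0=0$, we have $w^a=(z/b_{-1})^a(1+O(z^{-2}))$. So $U_0$ has no modes $n=\pm1$, and the terms $X\ep^n\Phi_\nu$ and $X^{-1}\ep^{-n}\Phi_{-\nu}$ with $n\ne0$ do not contribute to $U_1$. The series for $\Phi_{\pm\nu}$ then give
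\[
U_1=\bar z\int w^a\,dz-z\int\bar w^{-a}\,d\bar z+\sum_{n\le0}f_nw^{a+n}-\sum_{n\ge0}g_n\bar w^{-a-n},
\]
where the primitives are those of flux $a$. The ratio of the coefficients of $z^a$ and $\bar z^{-a}$ in an admissible solution is a fixed multiple of $X$. Hence $\p_\ep\log\xi(a,0)=f_0-g_0$. Now
\[
\int w^adz=\sum_{n\ge-1}\frac{nb_n}{n-a}\,w^{a-n},\qquad
\int\bar w^{-a}d\bar z=\sum_{n\ge-1}\frac{n\bar b_n}{n+a}\,\bar w^{-a-n}.
\]
The coefficient of $w^a$ in the equation $U_1=0$ on $|w|=1$ therefore yields
\begin{equation}\label{first}
\p_\ep\log\xi(a,0)=\sum_{n\ge-1}\frac{2an\,|b_n|^2}{a^2-n^2}.
\end{equation}
The right side is meromorphic in $a\in\C$, and is the same for both domains. Its residue is $|b_1|^2-b_{-1}^2$ at $a=1$, and $n|b_n|^2$ at $a=n\ge2$. This proves (1).

(2) Fix a small $\ka>0$. Take $L=\log(1/\ep)+2t$ with $t$ small, and let $a\to0$. The radial function of the $n$th mode becomes a multiple of $K_n(\ka r)+(-1)^nt\,I_n(\ka r)$. Let $\mathsf K,\mathsf I,\mathsf I',\Pi$ be the diagonal operators with entries $K_n(\ka)$, $I_n(\ka)$, $\ka I_n'(\ka)$, $(-1)^n$. Up to an invertible diagonal right factor common to both domains, changing $t$ from $0$ replaces $M$ by
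\[
M+t\,(N\mathsf I-\mathsf I')\,\Pi\,\mathsf K^{-1}.
\]
By Proposition \ref{BLOCH}, $d(t)=\det\big(1+tM^{-1}(N\mathsf I-\mathsf I')\Pi\mathsf K^{-1}\big)$ is the same for both domains.

For a sequence $c$, let $U=\sum c_nI_n(\ka r)e^{in\theta}$ and $\mathcal Ec=U|_\Gamma$. Let $V$ be the decaying exterior solution equal to $U$ on $\Gamma$. Since $U-V$ vanishes on $\Gamma$, we have $M(V|_{r=1})=(N\mathsf I-\mathsf I')c$. On the other hand, $V$ is the single layer potential of $\mathcal S_\ka^{-1}\mathcal Ec$. The addition formulas
\begin{align*}
K_0(\ka|z-z'|)&=\sum_nK_n(\ka r)I_n(\ka r')e^{in(\theta-\theta')}\qquad(r>r'),\\
I_0(\ka|z-z'|)&=\sum_n(-1)^nI_n(\ka r)I_n(\ka r')e^{in(\theta-\theta')}
\end{align*}
give $M^{-1}(N\mathsf I-\mathsf I')=\mathsf K\,\mathcal E^*\mathcal S_\ka^{-1}\mathcal E$ and $\mathcal E\Pi\mathcal E^*=\mathcal I_\ka$. Conjugation by $\mathsf K$ does not change principal minors. Thus
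\[
d(t)=\det\big(1+t\,\mathcal E^*\mathcal S_\ka^{-1}\mathcal E\Pi\big)=\det\big(1+t\,\mathcal S_\ka^{-1}\mathcal I_\ka\big).
\]
This is entire in $t$ and analytic in $\ka>0$, which proves (2).

(3) The last determinant continues analytically to $\ka=-ik$, for all $k>0$ outside a discrete set. Writing $U-V$ in terms of Hankel functions shows that the scattering matrix is conjugate to the continuation of $1-i\pi\Pi\mathcal E^*\mathcal S_\ka^{-1}\mathcal E$. So the two scattering matrices have the same eigenvalues different from $1$.

For fixed $k$, these eigenvalues accumulate at $1$ from one side of the unit circle only. By the theorem of Eckmann and Pillet \cite{EP95}, $k_0^2$ is a Dirichlet eigenvalue of $\Omega$ of multiplicity $m$ if and only if exactly $m$ of them converge to $1$ from the other side as $k\uparrow k_0$. This proves (3), which is not used below.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{COR}}]
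Normalize $b_0=0$. Rotating $\Omega$ through the angle $t$ multiplies $b_n$ by $e^{i(n+1)t}$, and we say that $b_n$ has \emph{weight} $n+1$. The rotations preserving $\Omega$ are thus determined by the set $J=\{n\ge1:b_n\ne0\}$. This proves (1).

(2) The $b_n$ are continuous along the family, by Carath\'eodory's kernel theorem. An axis of symmetry means that they are all real after a rotation. Consider a finite product $\prod_{n\in J}b_n^{k_n}$ of weight zero, with $k_n\in\Z$. It is rotation invariant, hence real. It has constant modulus, so it is constant. The ratios $b_n(\Omega_t)/b_n(\Omega_0)$ therefore define a unitary character of the subgroup of $\Z$ generated by the weights. This character extends to $\Z$, and so is given by a rotation.

(3) Write $\sqrt{\Psi'/b_{-1}}=1-\sum_ke_kw^{-k}$. The perimeter, which is a heat invariant, equals $2\pi b_{-1}(1+\sum|e_k|^2)$. All Taylor coefficients of $1-\sqrt{1-x}$ of positive order are positive. So $e_k$ is a combination, with positive coefficients, of all monomials of weight $k$ in $b_1,b_2,\dots$. For given capacity and given $|b_n|$, the perimeter is therefore largest when all $b_n\ge0$. Any other domain attaining this value has all its non-zero monomials of equal weight on one ray. Their arguments define a character of the semigroup generated by the weights. This character extends to $\Z$, and so is again given by a rotation.
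\end{proof}

\section{Domains with a center of symmetry; Proof of Theorem \ref{MAIN}}\label{SYM}

Let $\Omega\in\mathcal C$ be symmetric about the origin and not a disc. Parametrize $\Gamma$ by $\gamma(\theta)=r(\theta)e^{i\theta}$, and normalize $\max r=1$. The analytic function $V=1-r\ge0$ has finitely many zeros, which we call \emph{wells}. They are the ends of the diameters. Let $2m$ be the largest order of vanishing of $V$, and call the wells of that order \emph{principal}.

On the circle with measure $d\theta$, consider the operators with kernels
\[
\bS(\theta,\theta')=\frac\ka\pi K_0\big(\ka|\gamma(\theta)-\gamma(\theta')|\big),\qquad
\bA(\theta,\theta')=\ka e^{-2\ka}I_0\big(\ka|\gamma(\theta)+\gamma(\theta')|\big).
\]
We have $\bS>0$, and $\bA\ge0$ by the addition formula. Let $\mu_0(\ka)\ge\mu_1(\ka)\ge\cdots$ be the eigenvalues of $\bS^{-1}\bA$. The antipodal map commutes with $\mathcal S_\ka$ and $\mathcal I_\ka$. Splitting into even and odd functions, we see that
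\begin{equation}\label{mu}
\text{the $\mu_J$ are the absolute values of the eigenvalues of }\ \pi e^{-2\ka}\,\mathcal S_\ka^{-1}\mathcal I_\ka .
\end{equation}

\subsection{Formal eigenvalues of a well}
Write $\delta=\theta'-\theta\in[-\pi,\pi]$. Then
\begin{equation}\label{chord}
|\gamma(\theta)\pm\gamma(\theta')|^2=\big(r(\theta)\pm r(\theta')\big)^2\mp4r(\theta)r(\theta')\sin^2(\delta/2).
\end{equation}
At a principal well $\theta_0$, let $V(\theta_0+\theta)=v\theta^{2m}+\sum_{k>2m}v_k\theta^k$, where $v>0$. Put
\[
\ell=\ka^{-1/(m+1)},\quad\tau=\ell^{m-1},\quad\theta=\theta_0+\ell x,\quad w_k=v_k\ell^{k-2m},\quad W(x)=vx^{2m}+\sum_{k>2m}w_kx^k .
\]
Thus $V=\ell^{2m}W$ and $\ka V=\tau W$. We expand $\bA$ and $\bS$, treating $\ell$ and the $w_k$ as independent formal variables.

In $\bA$ substitute $\delta=\ka^{-1/2}u$, so that $x'=x+\sqrt\tau\,u$. By \eqref{chord} and the expansion $I_0(t)\sim e^t(2\pi t)^{-1/2}(1+\frac1{8t}+\cdots)$, the kernel becomes
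\[
(4\pi)^{-1/2}\exp\big(-u^2/4-\tau W(x)-\tau W(x')\big)\,(1+\cdots)\,du .
\]
The dots denote a power series without constant term in $\ka^{-1}=\tau\ell^2$, $\ell^{2m}W(x)$ and $\ell^{2m}W(x')$, whose coefficients are polynomials in $u^2$. Odd powers of $\sqrt\tau$ disappear on integration in $u$.

In $\bS$ substitute $\delta=u/\ka$, so that $x'=x+\ell^mu$. Then
\begin{equation}\label{Sform}
\bS f(\theta)=\frac1\pi\int_{|u|\le\pi\ka}K_0\big(|u|\,b(\theta,u/\ka)\big)f(\theta+u/\ka)\,du,\qquad
b(\theta,\delta)=\frac{|\gamma(\theta+\delta)-\gamma(\theta)|}{|\delta|}.
\end{equation}
The function $b$ is smooth and positive, and formally $b=1+O(\ell^{2m})$ by \eqref{chord}. Also $K_0(|u|)/\pi$ is an even probability density, and $\ell^{2m}=\tau\ell^{m+1}$. Altogether, as formal series in $(\ell,w)$,
\begin{equation}\label{formal}
\bA=e^{-\tau W}e^{\tau\p_x^2}e^{-\tau W}+O(\tau\ell^2),\qquad\bS=1+O(\tau\ell^2).
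\end{equation}
The coefficients depend only on $m$ and $v$. They are differential operators with polynomial coefficients or, if $m=1$, may have kernels equal to a polynomial times a Gaussian. In either case they preserve the Schwartz space.

If $m>1$, then $(\bS-\bA)/\tau=-\p_x^2+2W+O(\ell)$. If $m=1$, then $\tau=1$, and by Mehler's formula $e^{-vx^2}e^{\p_x^2}e^{-vx^2}$ has dilated Hermite functions as eigenfunctions, with eigenvalues $e^{-(j+1/2)\omega}$, where $\cosh\omega=1+4v$. In both cases the unperturbed eigenvalues are simple, and the reduced resolvents preserve the Schwartz space. Formal perturbation theory therefore solves $\bA\phi=e^{-\tau E}\bS\phi$ by power series $\phi_j(\ell,w)$, with Schwartz coefficients, and $E_j(\ell,w)$, for $j=0,1,\dots$. They have the following properties.
\begin{itemize}
\item The series $E_j(\ell,w)$ depends only on $m$, $v$ and $j$. It is invariant under $w_k\mapsto(-1)^kw_k$, which corresponds to $x\mapsto-x$.
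\item If $m>1$, then $E_j(0,w)$ is the perturbation series of the $j$th eigenvalue of $-\p_x^2+2W$. If $m=1$, then $e^{-E_j(0,w)}$ is that of the $j$th eigenvalue of $e^{-W}e^{\p_x^2}e^{-W}$.
\end{itemize}
In particular, if $e_j$ are the eigenvalues of $-\p_x^2+x^{2m}$, the constant term is
\begin{equation}\label{lead}
E_j^0(v)=\begin{cases}(j+\frac12)\,\omega,&m=1,\\ (2v)^{1/(m+1)}e_j,&m>1.\end{cases}
\end{equation}
Substituting $w_k=v_k\ell^{k-2m}$ in $E_j$ gives a power series in $\ell$. We call it the $j$th \emph{formal eigenvalue} of the well.

\begin{prop}\label{WELLS}
For each $J$, $-\tau^{-1}\log\mu_J(\ka)$ has an asymptotic expansion in powers of $\ell$ as $\ka\to\infty$. These expansions are exactly the formal eigenvalues of the principal wells.
\end{prop}

\begin{proof}
We follow the usual scheme for potential wells \cite{HS84}: we construct quasimodes, and then count eigenvalues.

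Let $H^s_\ka$ be the Sobolev space on the circle with norm $\|(1-\ka^{-2}\p_\theta^2)^{s/2}f\|_{L^2}$. The quantity $\langle\bS f,f\rangle$ is $2\ka$ times the squared norm of the measure $f\,d\theta$ on $\Gamma$, in the norm dual to $(\int_{\R^2}|\nabla U|^2+\ka^2|U|^2)^{1/2}$. By the trace and extension theorems, it is comparable to $\|f\|^2_{H_\ka^{-1/2}}$, uniformly for $\ka\ge1$. Let $\mathcal H$ be $H^{-1/2}$ with the inner product $\langle\bS\cdot,\cdot\rangle$. Then $\bS^{-1}\bA$ is self-adjoint on $\mathcal H$, and $\bS^{-1}:H^{1/2}_\ka\to\mathcal H$ is uniformly bounded.

Truncate the series $\phi_j$ and $E_j$ at a high order in $\ell$, and multiply $\phi_j$ by a fixed cutoff near $\theta_0$. The kernels above decay exponentially in $u$, and the coefficients of $\phi_j$ are Schwartz functions. So Taylor's formula shows that, after normalization in $L^2$, $(\bA-e^{-\tau E_j}\bS)\phi_j=O(\ell^N)$ in $H^1_\ka$, with $N$ as large as we please. Any finite set of these quasimodes is asymptotically orthonormal in $\mathcal H$.

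Fix $E>0$ different from all the numbers \eqref{lead}. Let $d$ be the number of pairs (principal well, $j$) with $E_j^0(v)<E$. By the spectral theorem, a formal eigenvalue occurring $d'$ times among these pairs is within $O(\ell^N)$ of at least $d'$ of the numbers $-\tau^{-1}\log\mu_J$, for every $N$. Distinct series are separated by a fixed power of $\ell$. It therefore suffices to show that at most $d$ of the $\mu_J$ exceed $e^{-\tau E}$, for large $\ka$.

\emph{Comparison with a simpler operator.} Let $\bK=e^{-\ka V}e^{\p_\theta^2/\ka}e^{-\ka V}$. We claim that
\begin{equation}\label{compare}
\|\bS^{-1}\bA-\bK\|_{\mathcal H\to\mathcal H}=O(1/\ka).
\end{equation}
Put $\Lambda=V(\theta)+V(\theta')+\delta^2/4$. By \eqref{chord}, $2-|\gamma(\theta)+\gamma(\theta')|$ is at least $c\Lambda$. For $|\delta|\le1$ it equals $\Lambda+O(\Lambda^2)$, and the gradient of the remainder is $O(\Lambda^{3/2})$, because $V'^2\le CV$. It follows that the kernel of $\bA-\bK$ is $O(\ka^{-1/2}e^{-c\ka\delta^2})$. The same bound holds after applying $\ka^{-1}\p_\theta$, or $\ka^{-1}\p_{\theta'}$, or both. By Schur's test, $\bA-\bK$ is $O(1/\ka)$ from $H_\ka^{-1}$ to $H_\ka^1$.

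Next, $b(\theta,\delta)=1+O(V(\theta+\delta)+|\delta|)$, and $|K_0(|u|b)-K_0(|u|)|\le C|b-1|e^{-c|u|}$. So \eqref{Sform} gives, in $L^2$ norms,
\[
\|(\bS-1)f\|\le C\big(\|Vf\|+\ka^{-1}\|f\|+\ka^{-2}\|f''\|\big),\qquad\|[\ka^{-1}\p_\theta,\bS]\|\le C/\ka .
\]
In Schur's test for $\bK$, a factor $V$ gains $1/\ka$ and each derivative loses only $\ka^{1/2}$. Hence $\bK=O(1)$ and $(\bS-1)\bK=O(1/\ka)$ from $H_\ka^{-1}$ to $H^1_\ka$. Since $\bS^{-1}\bA-\bK=\bS^{-1}(\bA-\bS\bK)$, this proves \eqref{compare}.

\emph{Counting for $\bK$.} Choose $E'>E$ so that $[E,E']$ contains none of the numbers \eqref{lead}. We show that $\bK$ has at most $d$ eigenvalues above $e^{-\tau E'}$, for large $\ka$. If $m=1$, then after rescaling at the wells $\bK$ converges in Hilbert--Schmidt norm to the direct sum of the operators $e^{-vx^2}e^{\p_x^2}e^{-vx^2}$, and the assertion follows.

If $m>1$, the eigenvalues of $\bK$ are the max-min values of $\langle e^{-2\ka V}f,f\rangle/\langle e^{-\p_\theta^2/\ka}f,f\rangle$. For $\|f\|=1$ this quotient is at most $(1+\langle\mathbf Lf,f\rangle)^{-1}$, where
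\[
\mathbf L=-\ka^{-1}\p_\theta^2+1-e^{-2\ka V}.
\]
We bound $\mathbf L$ from below by Neumann bracketing. On the interval $|\theta-\theta_0|\le\rho\ell$ about a principal well, $\mathbf L/\tau$ converges after rescaling to $-\p_x^2+2vx^{2m}$ on $[-\rho,\rho]$. On the interval $|\theta-\theta_0|\le\ka^{-1/(m'+1)}$ about a well of order $2m'<2m$, the lowest eigenvalue is at least $c\ka^{-(m'-1)/(m'+1)}$, which is much larger than $\tau$. Elsewhere the potential is at least $c\rho^{2m}\tau$ for large $\ka$. Taking $\rho$ large gives the assertion.

\emph{Conclusion.} There is thus a point $z_0\in(e^{-\tau E'},e^{-\tau E})$ at distance at least $c\tau$ from $\operatorname{Spec}\bK\subset[0,1]$. Since $\bK$ is self-adjoint on $L^2$, the identity
\[
(z-\bK)^{-1}=z^{-1}+z^{-2}\bK+z^{-2}\bK(z-\bK)^{-1}\bK
\]
shows that $(z-\bK)^{-1}=O(1/\tau)$ on $\mathcal H$, both on the circle with diameter $[z_0,2]$ and for $z\ge2$. As $1/\ka=o(\tau)$, \eqref{compare} and the stability of Riesz projections show that $\bS^{-1}\bA$ and $\bK$ have the same number of eigenvalues above $z_0$. This number is at most $d$.
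\end{proof}

\subsection{Recovering the boundary}
We need two facts about the model operators. They are proved in Section \ref{APP}. Write $\p_k=\p/\p w_k$, and evaluate all derivatives of $E_j$ at $\ell=0$, $w=0$.

\begin{lemm}\label{MATCH}
Fix $m$, $v>0$, and finitely many numbers $v'>v$. There are infinitely many $j$ such that $E_j^0(v)\ne E_{j'}^0(v')$ for all of these $v'$ and all $j'$.
\end{lemm}

\begin{lemm}\label{DECOUPLE}
Let $p,q>2m$ be odd, let $k=p+q-2m$, and let $c\in\R$. Then $\p_p\p_qE_j=c\,\p_kE_j$ for only finitely many $j$.
\end{lemm}

Note also that, for even $k$, $\p_kE_j$ is twice the mean of $x^k$ in the $j$th unperturbed eigenfunction. In particular it is positive.

\begin{proof}[\textbf{Proof of Theorem \ref{MAIN}}]
Normalize $b_0=0$ for both domains. Central symmetry means that $b_n=0$ for all even $n$. By Theorem \ref{EXT}(1), $\Omega_2$ is centrally symmetric, and if either domain is a disc then the other is a congruent disc. Suppose that neither is a disc.

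By Proposition \ref{WELLS} and scaling, the spectral radius of $\mathcal S_\ka^{-1}\mathcal I_\ka$ is comparable to $e^{2\ka\max r}$ for large $\ka$. By Theorem \ref{EXT}(2), the two domains therefore have the same $\max r$, which we take to be $1$. By \eqref{mu} they have the same $\mu_J(\ka)$. Since $-\log\mu_0$ is comparable to $\ka^{-(m-1)/(m+1)}$, they have the same $m$. Hence they have the same set of formal eigenvalues.

Among the principal wells of both domains, choose one with the least $v$. Say that it belongs to $\Omega_1$; the roles of the domains are now symmetric. For each $j$ given by Lemma \ref{MATCH}, its $j$th formal eigenvalue must come from a well of $\Omega_2$ with the same $v$. The index is also the same, because $E_j^0(v)$ is strictly increasing in $j$. There are finitely many wells. So we obtain one well in each domain, with the same $v$, whose $j$th formal eigenvalues agree for all $j$ in an infinite set $\mathcal J$.

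Let $V_1,V_2$ be the Taylor series of $V$ at these two wells. Write them as $V_i=V_i^e+V_i^o$, with $V_i^e$ even and $V_i^o$ odd. Let $k,p,q$ be the orders of vanishing of
\[
V_1^e-V_2^e,\qquad f=\tfrac12(V_1^o+V_2^o),\qquad g=\tfrac12(V_1^o-V_2^o),
\]
the order being $\infty$ for the zero series. Put $k'=p+q-2m$. Suppose that $\min(k,k')<\infty$.

We pass from $V_2$ to $V_1$ in two stages. Changing the even part alters the $j$th formal eigenvalue by
\[
\alpha\,\p_kE_j\,\ell^{k-2m}+O(\ell^{k-2m+1}),
\]
where $\alpha\ne0$ is the leading coefficient of $V_1^e-V_2^e$. Then we change the odd part from $f-g$ to $f+g$. The resulting difference is odd in $g$. By the reflection invariance of $E_j$, it is also odd in $f$. So each of its monomials contains a coefficient of $f$ and a coefficient of $g$, and it equals
\[
\beta\,\p_p\p_qE_j\,\ell^{k'-2m}+O(\ell^{k'-2m+1}),
\]
where $\beta\ne0$ is twice the product of the leading coefficients of $f$ and $g$. If $k$ or $k'$ is infinite, the corresponding change is zero.

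For $j\in\mathcal J$ the two changes add up to zero. If $k<k'$, this contradicts $\p_kE_j>0$. If $k'\le k$, it gives $\p_p\p_qE_j=c\,\p_{k'}E_j$ for all $j\in\mathcal J$, with $c=0$ when $k'<k$ and $c=-\alpha/\beta$ when $k'=k$. This contradicts Lemma \ref{DECOUPLE}.

Hence $V_1^e=V_2^e$ and $V_1^o=\pm V_2^o$. That is, $V_2(\theta)=V_1(\pm\theta)$ as Taylor series. By analyticity, the radial functions of the two domains agree after a rotation and possibly a reflection.
\end{proof}

\section{Appendix on the model operators}\label{APP}

\subsection{Non-degenerate wells}
Let $m=1$.

\begin{proof}[Proof of Lemma \ref{MATCH} for $m=1$]
A coincidence means that $\omega'/\omega=(2j+1)/(2j'+1)$, where $\omega'>\omega$. If $2j+1$ is prime, this fraction is in lowest terms. So each $v'$ excludes at most one $j$ with $2j+1$ prime.
\end{proof}

\begin{proof}[Proof of Lemma \ref{DECOUPLE} for $m=1$]
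Let $(x^p)_{ij}$ denote matrix elements in the Hermite basis. The derivatives $\p_pE_j$ and $\p_qE_j$ vanish by parity, and perturbation theory gives
\[
\p_kE_j=2(x^k)_{jj},\qquad\p_p\p_qE_j=-4\sum_{i\ne j}\coth\frac{(i-j)\omega}2\,(x^p)_{ji}(x^q)_{ij}.
\]
Writing $x$ in terms of creation and annihilation operators, we see that both are polynomials in $j$. So if the relation in the lemma holds for infinitely many $j$, it holds for all $j$. Suppose that it does.

As in \cite{Ze09,HZ21}, we compare the first two iterates. As formal series in $w$,
\[
\sum_je^{-rE_j(0,w)}=(4\pi)^{-r/2}\int_{\R^r}\exp\Big(-\sum_{i\in\Z/r\Z}\Big[\tfrac14(x_i-x_{i+1})^2+2W(x_i)\Big]\Big)dx .
\]
Apply $\p_p\p_q-c\,\p_k$ at $w=0$. The left side gives zero. If $\mathbb E$ is expectation for the Gaussian measure at $w=0$, we conclude that
\[
G_r:=\frac{\sum_i\mathbb E[x_0^px_i^q]}{\mathbb E[x_0^k]}=-\frac c2\qquad\text{for all }r\ge1.
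\]

Let $g(\varrho)=\mathbb E[Y^pZ^q]$, where $Y,Z$ are jointly normal with mean zero, variance one and correlation $\varrho$. By Wick's formula, $g$ is an odd polynomial of degree $\min(p,q)\ge3$ with non-negative coefficients. For $r=1$ the variance of $x_0$ is $1/(4v)$. For $r=2$ the correlation of $x_0$ and $x_1$ is $\varrho=1/(1+4v)$, and their variance is $1/(4v(1+\varrho))$. Since $p+q=k+2$,
\[
G_1=\frac{g(1)}{4v\,(k-1)!!},\qquad G_2=\frac{g(1)+g(\varrho)}{4v\,(1+\varrho)\,(k-1)!!}.
\]
But $g(\varrho)<\varrho\,g(1)$. So $G_2<G_1$, a contradiction.
\end{proof}

\subsection{Degenerate wells}
Let $m>1$. We use the Bohr--Sommerfeld rules to all orders \cite{CdV05}. Suppose that $U$ is a smooth confining potential, and that for $E$ near $1$ the set $\{U\le E\}$ is an interval with $U'\ne0$ at its ends. If the $j$th eigenvalue $E$ of $-\hbar^2\p_y^2+U$ is near $1$, then
\begin{equation}\label{BS}
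2\pi\hbar\,(j+\tfrac12)\sim\Theta_0(E)+\hbar^2\Theta_2(E)+\hbar^4\Theta_4(E)+\cdots,
\end{equation}
where
\[
\Theta_0=2\int(E-U)_+^{1/2}dy,\qquad\Theta_2=-\frac1{12}\,\p_E\int U''\,(E-U)_+^{-1/2}dy .
\]
If $U$ depends smoothly on parameters, so do the coefficients, and the expansion is locally uniform.

The dilation $x=e_j^{1/2m}y$ turns $e_j$ into the eigenvalue $E=1$ for $U=y^{2m}$, with $\hbar=\hbar_j:=e_j^{-(m+1)/2m}$.

\begin{proof}[Proof of Lemma \ref{MATCH} for $m>1$]
For $U=y^{2m}$, the integral in $\Theta_2$ is a positive multiple of $E^{(m-1)/2m}$. So \eqref{BS} reads
\[
j+\tfrac12=A/\hbar_j+B\hbar_j+O(\hbar_j^3),\qquad A>0,\quad B\ne0 .
\]
For a given $v'$, a coincidence means that $\hbar_{j'}=\hbar_j/t$, with a fixed $t\ne1$. It implies
\[
(j'+\tfrac12)-t\,(j+\tfrac12)=\frac{B'}{j+\frac12}+O(j^{-3}),\qquad B'\ne0 .
\]
Suppose that this holds for $(j,j')$ and for $(j+g,j'+g')$, with $g\ge1$ fixed. Then $g'-tg=-B'gj^{-2}+O(j^{-3})$. This is impossible for large $j$, since $g'$ is an integer and the right side is non-zero and tends to zero. Thus the gaps between the excluded $j$ tend to infinity. Each $v'$ therefore excludes a set of density zero.
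\end{proof}

\begin{proof}[Proof of Lemma \ref{DECOUPLE} for $m>1$]
After a dilation, which changes $c$, we may assume that $2v=1$. Put $d=2m$ and $\mathcal D=\p_p\p_q-c\,\p_k$. Suppose that $\mathcal DE_j=0$ for infinitely many $j$. Since $(p-d)+(q-d)=k-d$, this relation is preserved by the dilation $x=e_j^{1/d}y$.

Let $\chi$ be an even cutoff equal to $1$ on $[-2,2]$. Let $\lambda(w)$ be the $j$th eigenvalue of $-\hbar_j^2\p_y^2+U$, where
\[
U=y^d+\chi(y)\sum_{i\in\{p,q,k\}}w_iy^i .
\]
The unperturbed eigenfunction decays exponentially outside $[-2,2]$, and the eigenvalue spacing is comparable to $\hbar_j$. So the cutoff has a negligible effect on the perturbation coefficients, and $\mathcal D\lambda(0)=O(\hbar_j^\infty)$.

The same spacing shows that $\lambda$ is holomorphic and bounded within distance $c_0\hbar_j$ of the small real $w$. Its derivatives of each order are thus bounded by a power of $1/\hbar_j$. By interpolation, \eqref{BS} may be differentiated in $w$. The first derivatives in $w_p$ and $w_q$ vanish by parity, and we obtain
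\[
\mathcal D\Theta_0(1)+\hbar_j^2\,\mathcal D\Theta_2(1)=O(\hbar_j^4)
\]
along a sequence $\hbar_j\to0$. Hence $\mathcal D\Theta_0(1)=\mathcal D\Theta_2(1)=0$.

Now drop the cutoff, and differentiate the integrals defining $\Theta_0$, $\Theta_2$ formally at $w=0$. Then $\mathcal D\Theta_0$ and $\mathcal D\Theta_2$ are homogeneous distributions in $E$, supported in $[0,\infty)$. Their degrees are $(k-m+1)/d$ and $(k-3m-1)/d$, both greater than $-1$. They vanish at $E=1$, so they vanish identically. Integrating against $e^{-E}$ gives
\[
\mathcal D\int e^{-U}dy=0,\qquad\mathcal D\int U''e^{-U}dy=0 .
\]

The moments $M_n=\int y^ne^{-y^d}dy$ satisfy $d\,M_{n+d}=(n+1)M_n$. The first equation says that $M_{k+d}+cM_k=0$, so $c=-(k+1)/d$. With this value, and with $p+q=k+d$, the left side of the second equation is
\begin{align*}
&\frac{k-1}d\,M_{k-2}\Big[(d-1)(k+d-1)-p(p-1)-q(q-1)+(k+1)(k-d+1)\Big]\\
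&\qquad=\frac{2(k-1)}d\,M_{k-2}\,(p-d+1)(q-d+1).
\end{align*}
This is positive, a contradiction.
\end{proof}

\end{document}
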